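\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{framed}
\usepackage[a4paper, total={6in, 8.6in}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{definition*}{Definition}

\newcommand{\lit}{\operatorname{lit}}
\newcommand{\E}{\mathbb{E}}

\title{Decision Tree Size via Covers and Real Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a Boolean function with a DNF and a CNF of size $N$ has a decision tree of size $2^{O(\log^2 N)}$. This is optimal, and removes the factor $\log n$ from the exponent in the 1989 bound of Ehrenfeucht and Haussler. We also show that a bounded-error randomized decision tree of size $R$ can be replaced by a deterministic one of size $2^{O(\log^3 R)}$. Our upper bounds evaluate real polynomials at a point of $(0,1)^n$ determined by the sizes of the subtrees still to be built, and our lower bound uses M\"obius numbers.
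\end{abstract}

\section{Introduction}

Every decision tree for a Boolean function $f:\{0,1\}^n\to\{0,1\}$ yields both a DNF and a CNF for $f$, by listing its accepting and its rejecting leaves. For \emph{depth} there is a classical converse: if the terms have width $k$ and the clauses have width $k'$, then $f$ has a tree of depth $kk'$. See \cite[Chapter 14]{Juk12} for background.

In this paper we determine the corresponding relation for \emph{size}.

\begin{leftbar}
\begin{definition*}
We write $S(f)$ for the least number of leaves in a decision tree for $f$, $N_1(f)$ for the least number of terms in a DNF for $f$, and $N_0(f)$ for the least number of clauses in a CNF for $f$.
\end{definition*}
\end{leftbar}

For instance, the majority of three bits has $N_0=N_1=3$ and $S=6$. Put $N=N_0+N_1$. Ehrenfeucht and Haussler \cite{EH89} proved that $S(f)\le 2^{O(\log^2 N\log n)}$. Jukna, Razborov, Savick\'y and Wegener \cite{JRSW99} found functions with $S(f)\ge 2^{\Omega(\log^2N)}$. Since $n$ may be polynomial in $N$, the worst-case value of $\log S$ was only known to lie between $\log^2N$ and $\log^3N$. To our knowledge this gap has remained open since. Our first result closes it, for every ratio between the sizes of the two formulas.

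\begin{framed}
\begin{maintheorem}[Decision Tree Size from a DNF and a CNF]\label{thm:main}
Every non-constant Boolean function $f$ satisfies
\[
\ln S(f)\;\le\;\big(1+\ln N_0(f)\big)\big(1+\ln N_1(f)\big).
\]
Conversely, for all integers $a,b\ge48$ there is a monotone function $f$ with $N_1(f)\le a$, $N_0(f)\le b$ and $\ln S(f)\ge\frac1{400}\ln a\cdot\ln b$.
\end{maintheorem}
\end{framed}

Our use of polynomials resembles the approach of Beniamini and Nisan \cite{BN21} to bipartite perfect matching. They regard both the function and its dual as \emph{cover functions}, identify the coefficients of the real polynomial of a cover function with the M\"obius numbers of a lattice, and read decision tree bounds off the two polynomials. We consider arbitrary functions, whose lattices need not be Eulerian. The top M\"obius number gives our lower bound. For the upper bound we use the \emph{values} of the two polynomials: at each point of $(0,1)^n$ one of them is at least $1/2$, so one of the two covers contains a subcube of large measure.

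The argument of \cite{EH89}, like that of Fredman and Khachiyan \cite{FK96} for monotone dualization, takes a short term and queries a variable on which it conflicts with many clauses. This amounts to using the point $(\frac12,\dots,\frac12)$. It makes progress on only one branch of the query, which is the source of the factor $\log n$. We instead give each value of each variable a probability proportional to the size of the subtree it would lead to. Weighting the branches of a single query in this way is familiar from the Prover--Delayer game of Beyersdorff, Galesi and Lauria \cite{BGL13}. The new step is to form these weights for all variables at once, and to choose the term according to the resulting product measure.

The same argument applies to partitions of the cube into subcubes, known in proof complexity as unsatisfiable \emph{hitting formulas}. Filmus, Hirsch, Riazanov, Smal and Vinyals \cite{FHRSV24} refuted these in tree-like resolution with size $2^{O(\log^3m)}$, and showed that the exponent $3$ cannot be lowered below $2$.

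\begin{leftbar}
\begin{corollary*}
An unsatisfiable hitting formula with $m$ clauses has a tree-like resolution refutation of size $2^{O(\log^2m)}$.
\end{corollary*}
\end{leftbar}

The second part of the paper concerns randomness. Let $R(f)$ be the least expected number of leaves of a randomized decision tree that computes $f$ with error at most $1/3$ on every input. Nisan \cite{Nis91} showed that deterministic depth is at most cubic in randomized depth. For size, the best bound we know of is due to Chattopadhyay, Dahiya, Mande, Radhakrishnan and Sanyal \cite{CDMRS23}, and reads $\log S(f)\le\log^4R(f)\cdot\mathrm{polylog}(n)$. We lower the exponent and remove the dependence on $n$.

\begin{framed}
\begin{maintheorem}[Randomized and Deterministic Size]\label{thm:rand}
Every non-constant Boolean function $f$ satisfies $\ln S(f)=O(\ln^3R(f))$.
\end{maintheorem}
\end{framed}

We do not know whether the exponent in Theorem \ref{thm:rand} is optimal. For depth, the cubic bound has very recently been improved by Kothari \cite{Kot26}. For zero-error trees, Theorem \ref{thm:main} gives the exponent $2$ (Corollary \ref{cor:zero}).

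Finally, consider trees that may query the $AND$ or the $OR$ of any set of input bits. Let $D^{AND,OR}$ and $R^{AND,OR}$ denote their deterministic and bounded-error depth. The following improves the fourth-power relation of \cite{CDMRS23}.

\begin{leftbar}
\begin{corollary*}
For every Boolean function $f$ on $n\ge2$ bits, $D^{AND,OR}(f)=O\big((R^{AND,OR}(f)\cdot\log n)^3\big)$.
\end{corollary*}
\end{leftbar}

\tableofcontents

\section{Preliminaries and Notation}

\subsection{Subcubes and Covers}

A \emph{literal} $\ell$ is a condition $x_i=0$ or $x_i=1$, and $\bar\ell$ is the opposite condition. A \emph{subcube} $Q\subseteq\{0,1\}^n$ is the set of points satisfying a consistent set of literals, denoted $\lit(Q)$. Two subcubes are disjoint if and only if one has a literal whose opposite is a literal of the other. A subcube is \emph{monochromatic} if $f$ is constant on it.

A \emph{weighting} $w$ assigns a non-negative real to each subcube, and $|w|$ is its total weight.

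\begin{leftbar}
\begin{definition}
Let $v\in\{0,1\}$. A weighting $w$ is a \textbf{$v$-cover} of $f$ if it is supported on subcubes contained in $f^{-1}(v)$, and $\sum_{Q\ni x}w(Q)\ge1$ for every $x\in f^{-1}(v)$.
\end{definition}
\end{leftbar}

A DNF gives a $1$-cover and a CNF gives a $0$-cover, with weight one for each term or clause. If $f$ takes the value $v$, then every $v$-cover has total weight at least $1$.

The restriction $f|_\ell$ is the function of the other $n-1$ variables obtained by imposing $\ell$. The restriction $w|_\ell$ is obtained by discarding the subcubes with the literal $\bar\ell$, deleting $\ell$ from the others, and adding the weights of subcubes that become equal. If $w$ is a $v$-cover of $f$, then $w|_\ell$ is a $v$-cover of $f|_\ell$.

\subsection{Polynomial Representations and Dual Functions}

We identify $f$ with the unique real multilinear polynomial that agrees with it on $\{0,1\}^n$. The \emph{dual} of $f$ is $f^\star(x)=1-f(\mathbf 1-x)$. Passing to the dual exchanges $N_0$ and $N_1$, and preserves $S$ and monotonicity.

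A point $p\in(0,1)^n$ defines a product measure on $\{0,1\}^n$, in which $x_i=1$ has probability $p_i$. We write $p(\ell)$ and $p(Q)=\prod_{\ell\in\lit(Q)}p(\ell)$ for the measures of a literal and of a subcube. Thus $p(Q)$ is the value at $p$ of the polynomial of $Q$'s indicator. By multilinearity,
\begin{equation}\label{eq:values}
f(p)=\Pr_{x\sim p}[f(x)=1],\qquad f^\star(\mathbf 1-p)=\Pr_{x\sim p}[f(x)=0].
\end{equation}

\subsection{The M\"obius Numbers of a Cover Function}

Let $f$ be monotone and non-constant. Its \emph{cover lattice} $\mathcal P$ consists of all unions of minterms of $f$, including the empty union $\hat0$, ordered by inclusion. Its M\"obius numbers are defined by $\mu(\hat0,\hat0)=1$ and $\mu(\hat0,U)=-\sum_{V\in\mathcal P,\,V\subsetneq U}\mu(\hat0,V)$ for $U\neq\hat0$.

\begin{leftbar}
\begin{fact}[{\cite[Section 3.1]{BN21}}]\label{fact:mobius}
For $f$ and $\mathcal P$ as above,
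$\displaystyle f(x)=-\sum_{\hat0\ne U\in\mathcal P}\mu(\hat0,U)\prod_{i\in U}x_i$.
\end{fact}
\end{leftbar}

This is stated in \cite{BN21} for families of bipartite graphs, and our variables may be taken to be the edges of $K_{1,n}$. When $f$ depends on all its variables, the top of $\mathcal P$ is $[n]$, and we write $\mu(f)=\mu(\hat0,[n])$. Then $-\mu(f)$ is the coefficient of $x_1\cdots x_n$ in $f$.

\subsection{Decision Trees}

Unless stated otherwise, a decision tree queries single bits, and never queries a bit twice on one path. Its leaves partition $\{0,1\}^n$ into subcubes. The definition of $S$ extends to functions with any finite range. A constant function has $S=1$, and for every literal $\ell$,
\begin{equation}\label{eq:split}
S(f)\le S(f|_\ell)+S(f|_{\bar\ell}).
\end{equation}
A \emph{randomized} decision tree is a probability distribution over decision trees.

\section{Decision Trees from Covers}

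This section proves Theorem \ref{thm:main}. We first isolate the rule for choosing a variable, which underlies all our upper bounds, and apply it to a pair of covers. We then derive the lower bound from M\"obius numbers, and end with several corollaries.

\subsection{Choosing a Variable}

In the next lemma, $\Psi_\ell$ should be thought of as the number of leaves needed once $\ell$ has been imposed.

\begin{leftbar}
\begin{lemma}\label{lem:choose}
Let a number $\Psi_\ell>0$ be given for each of the $2n$ literals, and define $p\in(0,1)^n$ by
\[
p(\ell)=\frac{\Psi_\ell}{\Psi_\ell+\Psi_{\bar\ell}}.
\]
Let $T$ be a subcube with $p(T)\ge e^{-L}$. Let $\pi$ be a distribution over subcubes with $\Pr_{Q\sim\pi}[Q\cap T=\emptyset]\ge\sigma>0$, and put $s_\ell=\Pr_{Q\sim\pi}[\bar\ell\in\lit(Q)]$. Then some $\ell\in\lit(T)$ satisfies
\[
\Psi_\ell+\Psi_{\bar\ell}\;\le\;\Psi_\ell\cdot\exp\big(L\cdot\min\{1,s_\ell/\sigma\}\big).
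\]
\end{lemma}
\end{leftbar}
\begin{proof}
Put $c_\ell=\ln(1/p(\ell))>0$, so that $\Psi_\ell+\Psi_{\bar\ell}=\Psi_\ell\, e^{c_\ell}$. We have $\sum_{\ell\in\lit(T)}c_\ell\le L$. A subcube disjoint from $T$ has the opposite of a literal of $T$, so $\lit(T)\neq\emptyset$ and $\sum_{\ell\in\lit(T)}s_\ell\ge\sigma$. Hence
\[
\sum_{\ell\in\lit(T)}\big(c_\ell-Ls_\ell/\sigma\big)\le0,
\]
and some $\ell\in\lit(T)$ has $c_\ell\le Ls_\ell/\sigma$. This literal also has $c_\ell\le L$.
\end{proof}

As an illustration, take $f=OR_n$ and $\Psi_\ell=S(f|_\ell)$. Then $p_i=1/(n+1)$ for all $i$. The subcube $\{\mathbf 0\}$, whose uniform measure is only $2^{-n}$, has measure at least $1/e$ under $p$.

\subsection{The Upper Bound}

Let $w_0$ be a $0$-cover and $w_1$ a $1$-cover of $f$. Define their \emph{budget} by
\[
\Psi(f,w_0,w_1)=\begin{cases}1&\text{if $f$ is constant,}\\ \exp\big((1+\ln|w_0|)(1+\ln|w_1|)\big)&\text{otherwise.}\end{cases}
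\]

\begin{leftbar}
\begin{lemma}\label{lem:budget}
Let $f$ be non-constant, and put $\Psi=\Psi(f,w_0,w_1)$ and $\Psi_\ell=\Psi(f|_\ell,w_0|_\ell,w_1|_\ell)$. Then some literal $\ell$ satisfies $\Psi_\ell+\Psi_{\bar\ell}\le\Psi$.
\end{lemma}
\end{leftbar}
\begin{proof}
Let $p$ be the point defined by the numbers $\Psi_\ell$ as in Lemma \ref{lem:choose}. The two values $f(p)$ and $f^\star(\mathbf 1-p)$ sum to $1$. The statement is symmetric in the two outputs, so by \eqref{eq:values} we may assume that $f(p)\ge1/2$. As $w_1$ is a $1$-cover,
\[
\tfrac12\le f(p)\le\sum_Qw_1(Q)\,p(Q).
\]
Thus some $T$ in the support of $w_1$ has $p(T)\ge1/(2|w_1|)\ge e^{-L}$, where $L=1+\ln|w_1|$.

Every subcube in the support of $w_0$ is disjoint from $T$. Apply Lemma \ref{lem:choose} with $\pi=w_0/|w_0|$ and $\sigma=1$. We get a literal $\ell$ for which, writing $s=s_\ell\le1$,
\[
\Psi_\ell+\Psi_{\bar\ell}\le\Psi_\ell\,e^{Ls}.
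\]
If $f|_\ell$ is constant, the right-hand side is at most $e^L\le\Psi$, since $|w_0|\ge1$. Otherwise both restricted covers have total weight at least $1$. The total weight of $w_0|_\ell$ is $(1-s)|w_0|\le e^{-s}|w_0|$, and that of $w_1|_\ell$ is at most $|w_1|$. Therefore
\[
\ln\Psi_\ell\le(1+\ln|w_0|-s)\,L=\ln\Psi-Ls,
\]
and again $\Psi_\ell\,e^{Ls}\le\Psi$.
\end{proof}

\begin{leftbar}
\begin{proposition}\label{prop:upper}
If $w_0$ is a $0$-cover and $w_1$ is a $1$-cover of $f$, then $S(f)\le\Psi(f,w_0,w_1)$.
\end{proposition}
\end{leftbar}
\begin{proof}
We use induction on $n$. The claim is trivial for constant $f$, which includes the case $n=0$. Otherwise, take $\ell$ from Lemma \ref{lem:budget}. By \eqref{eq:split} and the induction hypothesis, $S(f)\le\Psi_\ell+\Psi_{\bar\ell}\le\Psi$.
\end{proof}

\subsection{The Lower Bound}

For formulas of comparable size, a lower bound of the right order was obtained in \cite{JRSW99} by Fourier analysis. We use M\"obius numbers instead, and reach all pairs of sizes.

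\subsubsection{M\"obius Numbers and Leaves}

The following is the counting argument of Rivest and Vuillemin \cite{RV76}, expressed through Fact \ref{fact:mobius}.

\begin{leftbar}
\begin{lemma}\label{lem:leaves}
Let $f$ be monotone and non-constant, and consider a partition of $\{0,1\}^n$ into monochromatic subcubes. Every M\"obius number of the cover lattice is at most the number of parts in absolute value. If $f$ depends on all its variables, then at least $|\mu(f)|$ parts are single points.
\end{lemma}
\end{leftbar}
\begin{proof}
The polynomial $f$ is the sum of the indicator polynomials of the parts on which $f=1$. Each indicator is a product of factors $x_i$ and $1-x_j$ in distinct variables, so its coefficients lie in $\{-1,0,1\}$. It contains the monomial $x_1\cdots x_n$ only if the part is a single point. Now apply Fact \ref{fact:mobius}.
\end{proof}

\subsubsection{Small Covers with a Large M\"obius Number}

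Let $h_0$ be the majority of three bits, and let $h_{t+1}=(h_t\wedge h_t)\vee(h_t\wedge h_t)$, where the four copies have disjoint sets of variables.

\begin{leftbar}
\begin{lemma}\label{lem:family}
Put $u=2^t$. The function $h_t$ is monotone, depends on $n=3u^2$ variables, and has $|\mu(h_t)|=2^{n/3}$. It has a DNF with at most $6^u$ terms, and a CNF with at most $12^u$ clauses, each consisting of $2u$ variables.
\end{lemma}
\end{leftbar}
\begin{proof}
The cover lattice of $h_0$ has three elements between its bottom and its top, so $\mu(h_0)=2$. For $g,g'$ on disjoint non-empty sets of variables, the polynomials of $g\wedge g'$ and $g\vee g'$ are $gg'$ and $g+g'-gg'$. In both, the top coefficient is the product of the two top coefficients, up to sign. Hence $|\mu(h_{t+1})|=|\mu(h_t)|^4$, and $|\mu(h_t)|=2^{4^t}$.

The function $h_0$ has three terms, and three clauses of width $2$. By distributivity, one step of the recursion turns $\alpha$ terms into $2\alpha^2$ terms, turns $\beta$ clauses into $(2\beta)^2$ clauses, and doubles the width of the clauses. This gives $6^u/2$ terms, and $12^u/4$ clauses of width $2u$.
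\end{proof}

For $K\ge2$, let $g_{t,K}$ be obtained from $h_t$ by replacing each variable $x_i$ with $x_{i,1}\wedge\dots\wedge x_{i,K}$.

\begin{leftbar}
\begin{lemma}\label{lem:blowup}
We have $N_1(g_{t,K})\le6^u$, $\;N_0(g_{t,K})\le(12K^2)^u$ and $S(g_{t,K})\ge K^{3u^2/20}$.
\end{lemma}
\end{leftbar}
\begin{proof}
The substitution turns each term into one term, and each clause into $K^{2u}$ clauses. This proves the first two bounds.

Fix a tree for $g_{t,K}$, and let $n=3u^2$. For $j\in[K]^n$, let $\rho_j$ be the restriction that sets $x_{i,k}=1$ whenever $k\ne j_i$. It turns $g_{t,K}$ into $h_t$, and the leaves consistent with $\rho_j$ induce a partition of $\{0,1\}^n$ into monochromatic subcubes. By Lemmas \ref{lem:leaves} and \ref{lem:family}, at least $2^{n/3}$ of its parts are single points. The binary entropy of $1/20$ is less than $0.29$, so fewer than $2^{n/3}$ points have at most $n/20$ zeros. Hence some leaf $Q_j$ is consistent with $\rho_j$ and has the literal $x_{i,j_i}=0$ for more than $n/20$ indices $i$.

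If $Q_{j'}=Q_j$, then this leaf is also consistent with $\rho_{j'}$, which forces $j'_i=j_i$ at all those indices. So each leaf is chosen for at most $K^{n-n/20}$ vectors $j$, and there are at least $K^{n/20}$ leaves.
\end{proof}

\subsubsection{Completing the Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound is Proposition \ref{prop:upper}, applied to a smallest CNF and a smallest DNF.

For the lower bound we may assume that $a\le b$, by passing to the dual function. Let $u=2^t\ge1$ be the largest power of two with $48^u\le a$. Let $K$ be the largest integer with $(12K^2)^u\le b$. Then $K\ge2$, because $48^u\le b$. By Lemma \ref{lem:blowup}, the monotone function $f=g_{t,K}$ has $N_1(f)\le a$ and $N_0(f)\le b$.

The maximality of $u$ gives $48^{2u}>a$, so $u>\frac18\ln a$. Since $12(K+1)^2\le K^7$ for $K\ge2$, the maximality of $K$ gives $u\ln K>\frac17\ln b$. Therefore
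\[
\ln S(f)\ge\frac{3}{20}\cdot u\cdot u\ln K>\frac{3}{1120}\ln a\cdot\ln b>\frac1{400}\ln a\cdot\ln b.\qedhere
\]
\end{proof}

\subsection{Corollaries of Theorem \ref{thm:main}}

\begin{leftbar}
\begin{corollary}
Given a DNF and an equivalent CNF with $N$ terms and clauses in total, an equivalent decision tree can be constructed deterministically in time $\mathrm{poly}(n)\cdot2^{O(\log^2N)}$.
\end{corollary}
\end{leftbar}
\begin{proof}
Discard contradictory terms and tautological clauses, and maintain the two restricted lists of subcubes. The current function is constant exactly when one list is empty, so the budgets depend only on the lengths of the lists. At each node, query a variable that minimizes $\Psi_\ell+\Psi_{\bar\ell}$ up to a factor $1+1/n$. Such a variable can be found in time $\mathrm{poly}(n,N)$. By Lemma \ref{lem:budget}, the tree has at most $(1+1/n)^n\Psi\le e\Psi$ leaves.
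\end{proof}

\begin{leftbar}
\begin{corollary}
If a non-constant monotone function has $a$ minterms and $b$ maxterms, then all M\"obius numbers of its cover lattice are at most $\exp((1+\ln a)(1+\ln b))$ in absolute value.
\end{corollary}
\end{leftbar}
\begin{proof}
Combine Theorem \ref{thm:main} with Lemma \ref{lem:leaves}.
\end{proof}

By Lemma \ref{lem:family}, the functions $h_t$ attain this bound up to a constant factor in the exponent.

\begin{leftbar}
\begin{corollary}\label{cor:zero}
Let $f$ be non-constant. Suppose that a randomized tree with expected number of leaves $R_0$ never errs on $f$, and answers ``don't know'' with probability at most $1/2$ on each input. Then $\ln S(f)\le(1+\ln(2R_0))^2$.
\end{corollary}
\end{leftbar}
\begin{proof}
Let $w_v(Q)$ be twice the probability that $Q$ is a leaf labeled $v$. Then $w_v$ is a $v$-cover of total weight at most $2R_0$, and Proposition \ref{prop:upper} applies.
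\end{proof}

\subsubsection{Subcube Partitions and Hitting Formulas}

\begin{leftbar}
\begin{proposition}\label{prop:partition}
Let $\{0,1\}^n$ be partitioned into $m\ge2$ subcubes, and let $F$ map each point to its part. Then $\ln S(F)\le\ln m\cdot(1+\ln(m-1))$.
\end{proposition}
\end{leftbar}
\begin{proof}
We use induction on $n$. Put $\Psi_\ell=S(F|_\ell)$, and let $p$ be the associated point. Some part $T$ has $p(T)\ge1/m$. Apply Lemma \ref{lem:choose} with $L=\ln m$, $\sigma=1$, and $\pi$ uniform over the other $m-1$ parts. Together with \eqref{eq:split}, it gives $\ell\in\lit(T)$ such that
\[
\ln S(F)\le\ln S(F|_\ell)+s_\ell\ln m.
\]
The restricted partition has $m'$ parts, where $m'-1=(1-s_\ell)(m-1)$. If $m'=1$, then $\ln S(F)\le\ln m$ and we are done. Otherwise the induction hypothesis gives $\ln S(F|_\ell)\le\ln m\cdot(1+\ln(m-1)-s_\ell)$, and the claim follows.
\end{proof}

In an unsatisfiable hitting formula, every assignment falsifies exactly one clause. The sets of assignments falsifying the $m$ clauses thus form a subcube partition. It is standard that a decision tree which finds a falsified clause yields a tree-like resolution refutation with no more leaves (see \cite{Juk12}). This proves the first corollary stated in the introduction.

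\section{Randomized Decision Trees}

We now prove Theorem \ref{thm:rand}. The proof of Lemma \ref{lem:budget} had two ingredients: a monochromatic subcube of large measure, and a potential that drops when one of its literals is imposed. The leaves of a bounded-error tree need not be monochromatic, so both ingredients must be replaced.

\subsection{Definitions and Notation}

\begin{leftbar}
\begin{definition}\label{def:sep}
A weighting $w$ \textbf{separates} $f$ if:
\begin{enumerate}
\item $\sum_{Q\ni x}w(Q)=1$ for every point $x$. We write $\nu_x$ for the resulting distribution over the subcubes containing $x$.
\item $\Pr_{Q\sim\nu_x}[y\notin Q]\ge1/3$ whenever $f(x)\ne f(y)$.
\end{enumerate}
\end{definition}
\end{leftbar}

Given a bounded-error randomized tree for $f$, let $w(Q)$ be the probability that $Q$ is one of its leaves. If $f(x)\ne f(y)$, the tree gives different answers on $x$ and $y$ with probability at least $1/3$. Hence $w$ separates $f$, and $|w|$ is the expected number of leaves.

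If $w$ separates $f$, then $w|_\ell$ separates $f|_\ell$, and its total weight is at most $|w|$. If in addition $f$ is non-constant, then $|w|\ge4/3$. For the rest of the section, fix $R\ge4/3$ and put
\[
k=\lceil18\ln(72R)\rceil,\qquad L=2k\ln R=O(\ln^2R).
\]

Let $w$ separate $f$, with $|w|\le R$. For a distribution $\alpha$ over points, write $\alpha(Q)=\Pr_{x\sim\alpha}[x\in Q]$. By the first condition, $Q\mapsto w(Q)\alpha(Q)$ is a probability distribution. Define
\[
H_w(\alpha)=\sum_{Q:\,\alpha(Q)>0}w(Q)\,\alpha(Q)\ln\frac1{\alpha(Q)}.
\]
When $w$ comes from a randomized tree, this is the average entropy of the leaf reached by $x\sim\alpha$. Jensen's inequality gives
\begin{equation}\label{eq:entropy}
0\le H_w(\alpha)\le\ln|w|\le\ln R.
\end{equation}

\subsection{A Monochromatic Subcube of Large Measure}

The next lemma is a weighted form of the minimal sensitive block argument of Nisan \cite{Nis91}. Related sampling arguments appear in \cite{KT16,CDMRS23}.

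\begin{leftbar}
\begin{lemma}\label{lem:heavy}
Let $w$ separate $f$, with $|w|\le R$. For every $p\in(0,1)^n$ there is a monochromatic subcube $T$ with $p(T)\ge e^{-L}$.
\end{lemma}
\end{leftbar}
\begin{proof}
Put $c(Q)=\ln(1/p(Q))$. By \eqref{eq:entropy}, $\E_{y\sim p}\,\E_{Q\sim\nu_y}\,c(Q)=H_w(p)\le\ln R$. Fix a point $y$ with $\E_{Q\sim\nu_y}\,c(Q)\le\ln R$. Sample $Q_1,\dots,Q_k$ independently from $\nu_y$, and let $T=Q_1\cap\dots\cap Q_k$. This is a subcube containing $y$, and $c(T)\le\sum_jc(Q_j)$. By Markov's inequality, $c(T)>L$ with probability at most $1/2$.

Call a subcube $Q$ \emph{exposed} if $\Pr_{Q'\sim\nu_y}[Q\cap Q'=\emptyset]\ge1/18$. Let $W$ be the total weight of the exposed subcubes that meet $T$. An exposed subcube meets $T$ with probability at most $e^{-k/18}$, so $\E W\le Re^{-k/18}\le1/72$. Thus $W\ge1/18$ with probability at most $1/4$. Fix an outcome with $c(T)\le L$ and $W<1/18$.

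Suppose that $T$ is not monochromatic. Among the points of $T$ whose value differs from $f(y)$, let $z$ be closest to $y$. Let $B$ be the set of coordinates on which $z$ and $y$ differ. Flipping any coordinate $i\in B$ of $z$ gives a point of $T$ closer to $y$, and so changes the value of $f$. The second condition of Definition \ref{def:sep} now has two consequences:
\begin{itemize}
\item $Q'\sim\nu_y$ fixes some coordinate of $B$ with probability at least $1/3$.
\item For each $i\in B$, $Q\sim\nu_z$ fixes the coordinate $i$ with probability at least $1/3$.
\end{itemize}
If $Q'\ni y$ and $Q\ni z$ fix a common coordinate of $B$, they are disjoint. Sampling them independently, we obtain
\[
\frac19\le\Pr[Q\cap Q'=\emptyset]\le\Pr_{Q\sim\nu_z}[Q\text{ is exposed}]+\frac1{18}.
\]
So the exposed subcubes containing $z$ have total weight at least $1/18$. All of them meet $T$, which contradicts $W<1/18$.
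\end{proof}

\subsection{An Entropy Potential}

For non-constant $f$ and $v\in\{0,1\}$, let $H_v(f,w)$ be the maximum of $H_w(\alpha)$ over distributions $\alpha$ on $f^{-1}(v)$. The maximum exists by compactness. A distribution on the points satisfying $\ell$ has the same entropy with respect to $w$ and to $w|_\ell$. Hence $H_v(f|_\ell,w|_\ell)\le H_v(f,w)$ whenever $f|_\ell$ is non-constant.

The next lemma quantifies the decrease. Its first step is the usual optimality condition for channel capacity \cite{Gal68}, whose proof we include.

\begin{leftbar}
\begin{lemma}\label{lem:drop}
Let $\alpha$ attain $H_v(f,w)$, and put $\pi(Q)=w(Q)\alpha(Q)$. If $f|_\ell$ is non-constant, then
\[
H_v(f|_\ell,w|_\ell)\le H_v(f,w)-\Pr_{Q\sim\pi}[\bar\ell\in\lit(Q)].
\]
\end{lemma}
\end{leftbar}
\begin{proof}
All sums below range over subcubes of positive weight. Let $x\in f^{-1}(v)$, and let $\alpha_\varepsilon=(1-\varepsilon)\alpha+\varepsilon\delta_x$, where $\delta_x$ is the point mass at $x$. Every $Q\ni x$ has $\alpha(Q)>0$. Otherwise, passing from $\alpha$ to $\alpha_\varepsilon$ would gain $w(Q)\,\varepsilon\ln(1/\varepsilon)$ in one term and lose only $O(\varepsilon)$ in the others, contrary to maximality.

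The derivative of $H_w(\alpha_\varepsilon)$ at $\varepsilon=0$ therefore exists, and is at most $0$. Since $\sum_{Q\ni x}w(Q)=\sum_Qw(Q)\alpha(Q)=1$, this says that
\begin{equation}\label{eq:capacity}
\sum_{Q\ni x}w(Q)\ln\frac1{\alpha(Q)}\le H_w(\alpha).
\end{equation}

Now let $\beta$ be any distribution on the points of $f^{-1}(v)$ that satisfy $\ell$, and put $s=\Pr_{Q\sim\pi}[\bar\ell\in\lit(Q)]$. Summing over the subcubes with $\beta(Q)>0$,
\[
H_w(\beta)=\sum_Qw(Q)\beta(Q)\ln\frac1{\alpha(Q)}+\sum_Qw(Q)\beta(Q)\ln\frac{\alpha(Q)}{\beta(Q)}.
\]
The first sum is the average of the left-hand side of \eqref{eq:capacity} over $x\sim\beta$, so it is at most $H_w(\alpha)$. By Jensen's inequality, the second is at most $\ln\sum_{Q:\,\beta(Q)>0}\pi(Q)$. No subcube with $\beta(Q)>0$ has the literal $\bar\ell$, so this is at most $\ln(1-s)\le-s$.
\end{proof}

\subsection{Completing the Proof of Theorem \ref{thm:rand}}

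\begin{leftbar}
\begin{proposition}\label{prop:rand}
Let $f$ be non-constant, and let $w$ separate $f$, with $|w|\le R$. Then
\[
\ln S(f)\le L\cdot\big(1+3H_0(f,w)+3H_1(f,w)\big).
\]
\end{proposition}
\end{leftbar}
\begin{proof}
We use induction on $n$, keeping $R$ and $L$ fixed. Put $\Psi_\ell=S(f|_\ell)$, and let $p$ be the associated point. Lemma \ref{lem:heavy} gives a monochromatic subcube $T$ with $p(T)\ge e^{-L}$. Let $v$ be the value that $f$ does \emph{not} take on $T$. Let $\alpha$ attain $H_v(f,w)$, and put $\pi(Q)=w(Q)\alpha(Q)$. Thus $\pi$ is the average of $\nu_x$ over $x\sim\alpha$.

Let $x\in f^{-1}(v)$, and obtain $x'\in T$ from $x$ by imposing the literals of $T$. Then $f(x')\ne f(x)$, so $Q\sim\nu_x$ excludes $x'$ with probability at least $1/3$. Such a $Q$ fixes a coordinate on which $x$ and $x'$ differ, and is therefore disjoint from $T$. Averaging over $x\sim\alpha$, we get $\Pr_{Q\sim\pi}[Q\cap T=\emptyset]\ge1/3$.

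By Lemma \ref{lem:choose} with $\sigma=1/3$, and by \eqref{eq:split}, some literal $\ell$ satisfies
\[
\ln S(f)\le\ln S(f|_\ell)+L\cdot\min\{1,3s_\ell\}.
\]
If $f|_\ell$ is constant, then $\ln S(f)\le L$ and we are done. Otherwise, imposing $\ell$ lowers $H_v$ by at least $s_\ell$, by Lemma \ref{lem:drop}, and does not raise $H_{1-v}$. The induction hypothesis gives
\[
\ln S(f|_\ell)\le L\cdot\big(1+3H_0(f,w)+3H_1(f,w)\big)-3Ls_\ell,
\]
and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rand}]
Take $R=R(f)$, and let $w$ be the weighting of an optimal randomized tree. By Proposition \ref{prop:rand} and \eqref{eq:entropy}, $\ln S(f)\le L(1+6\ln R)=O(\ln^3R)$.
\end{proof}

\subsection{A Corollary of Theorem \ref{thm:rand}}

\begin{leftbar}
\begin{corollary}
For every Boolean function $f$ on $n\ge2$ bits, $D^{AND,OR}(f)=O\big((R^{AND,OR}(f)\cdot\log n)^3\big)$.
\end{corollary}
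\end{leftbar}
\begin{proof}
We may assume that $f$ is non-constant. We use the standard simulations between the two models (cf.\ \cite{CDMRS23}). An $AND$ or $OR$ query is computed by an ordinary tree with at most $n+1$ leaves, so $\ln R(f)\le R^{AND,OR}(f)\cdot\ln(n+1)$.

Conversely, an ordinary tree with $S\ge2$ leaves has a node whose subtree holds between $S/3$ and $2S/3$ of them. The inputs reaching this node form a subcube, and membership in a subcube is decided by one $AND$ query and one $OR$ query. If the input reaches the node, continue in its subtree. If not, delete that subtree and replace its parent by its sibling. In either case at most $2S/3$ leaves remain. Hence $D^{AND,OR}(f)=O(\log S(f))$, and Theorem \ref{thm:rand} completes the proof.
\end{proof}

\end{document}
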